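# Alignment of random regular graphs: information-theoretic and computational limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the alignment of two correlated random $d$-regular graphs. The second graph is obtained from the first by keeping each edge with probability $s$, rewiring the others, and relabeling the vertices. Almost all neighborhoods look alike in this model, so methods based on correlation detection in trees do not apply.

We prove that partial recovery is feasible if and only if $s(d-1)>1$. The largest fraction of vertices that can be matched with vanishing error is the relative size of the 2-core of the intersection graph. We reach this fraction in time $\exp(n^{\delta^\star}\mathrm{polylog}\,n)$, where
$$\delta^\star=\frac{2\log(1/s)}{\log((d-1)/s)}.$$
We then prove a lower bound against polynomials of degree $n^{\delta}$, for every $\delta<\delta^\star$. In the low-degree sense, any constant amount of noise therefore makes the problem hard, and the exponent of our algorithm cannot be improved. The lower bound rests on a rank argument that needs no explicit orthogonal basis.

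## 1. Introduction

### 1.1 Aligning graphs without local information

Graph alignment asks for the hidden vertex correspondence between two correlated graphs. For sparse Erdős–Rényi graphs with mean degree $\lambda$ and correlation $s$, partial recovery is feasible exactly when $\lambda s>1$ [GML21, DD]. For large $\lambda$, it is feasible in polynomial time once $s^2$ exceeds Otter's constant $0.338\ldots$ [GMS, MWXY]. These efficient methods compare the tree-like neighborhoods of candidate pairs of vertices.

In a random regular graph these neighborhoods carry no information. Ganassali's thesis [Gan] ends by asking for the information-theoretic and computational limits of alignment in that case. The question also appears in [GML22, PSSZ]. We answer the first part, and we answer the second within the low-degree framework.

**The correlated regular model.** Fix $d\ge3$, let $N=dn$ be even, and let $\Omega=[n]\times[d]$ be the set of *half-edges*.

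1. Draw a uniform perfect matching $M$ of $\Omega$.
2. Keep each pair of $M$ independently with probability $s$, which gives $K\subset M$.
3. Complete $K$ into a perfect matching $M'$ by pairing the remaining half-edges uniformly.

Let $G,G'$ be the $d$-regular multigraphs on $[n]$ defined by $M,M'$. We call the multigraph $K$ the *intersection graph*. We observe $G$ and the relabeling $H$ of $G'$ by an independent uniform permutation $\pi^\star$. We write $\mathbb P$ for this model, and $\mathbb Q$ for the null model in which $G$ and $H$ are independent with the same marginals.

**Recovery tasks.** An estimator is an injective map $\hat\pi:\mathcal C\to[n]$, with $\mathcal C\subset[n]$, computed from $(G,H)$ and possibly randomized. As in [Gan], let
$$\mathrm{ov}(\hat\pi)=\frac1n\,|\{u\in\mathcal C:\hat\pi(u)=\pi^\star(u)\}|,\qquad \mathrm{err}(\hat\pi)=\frac{|\mathcal C|}{n}-\mathrm{ov}(\hat\pi).$$
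*Partial recovery* means that $\mathrm{ov}$ is bounded away from $0$ with high probability (w.h.p.). It is *one-sided* if moreover $\mathrm{err}=o_{\mathbb P}(1)$.

### 1.2 Main results

Let $\mu=s(d-1)$, and let $\theta$ be the largest solution in $[0,1]$ of $\theta=s(1-(1-\theta)^{d-1})$. Define
$$c_1=\mathbb P(\mathrm{Bin}(d,\theta)\ge1),\qquad c_2=\mathbb P(\mathrm{Bin}(d,\theta)\ge2).$$
These are the limiting fractions of vertices in the giant component and in the 2-core of $K$. Both are positive if $\mu>1$ and zero otherwise.

**Theorem 1 (Converse part).** *Fix $s\in(0,1)$. Every estimator satisfies $\mathrm{ov}\le c_1+o_{\mathbb P}(1)$. If $\mathrm{err}=o_{\mathbb P}(1)$, then $\mathrm{ov}\le c_2+o_{\mathbb P}(1)$.*

The next two results also allow the noise to vanish. They assume that
$$s=s_n\to s_\infty\in\Big(\frac1{d-1},1\Big],\qquad 1-s\ge\frac1{\log n},\tag{A}$$
and $\theta,c_2$ are then evaluated at $s_\infty$. The exponent $\delta^\star$ is evaluated at $s$, and satisfies
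$$\delta^\star=\frac{2\log(1/s)}{\log((d-1)/s)},\qquad 1-\delta^\star=\frac{\log\mu}{\log((d-1)/s)}.\tag{1}$$
It decreases from $1$ at the threshold $\mu=1$ to $0$ at $s=1$.

**Theorem 2 (Achievability part).** *Under (A), the algorithm* `SphereAlign` *of Section 4 runs in time $\exp(O(n^{\delta^\star}\log^{10}n))$. Its output satisfies $\mathrm{ov}\ge c_2-o_{\mathbb P}(1)$ and $\mathrm{err}=o_{\mathbb P}(1)$.*

**Theorem 3 (Low-degree lower bound).** *Assume (A) and $1-s\ge(\log\log n)^3/\log n$. Fix $\eta\in(0,1)$ and let $D=n^{(1-\eta)\delta^\star}$. There are a constant $C=C(d,s_\infty,\eta)$ and an event $\mathcal G$, determined by $K$, with $\mathbb P(\mathcal G)\to1$, such that the following holds for large $n$. For all $u,u'\in[n]$ and every polynomial $f$ of degree at most $D$ in the adjacency matrices of $G$ and $H$,*
$$\big|\mathbb E[f\,\mathbf 1_{\mathcal G}\mid\pi^\star(u)=u']\big|\le e^{C/(1-s)}\sqrt{\mathbb E_{\mathbb Q}[f^2]}.$$

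**Corollary 4.** *In the setting of Theorem 3:*

(i) *Let $(f_{uu'})$ be a matrix of polynomials of degree at most $D$ with $\sum_{u,u'}\mathbb E_{\mathbb Q}f_{uu'}^2\le n$, as holds for the $0/1$ matrix of any estimator. Then*
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\,\frac1n\sum_u f_{u\pi^\star(u)}\Big]\le n^{-1/2+o(1)}.$$

(ii) *For fixed $s$, no polynomial $f$ of degree at most $D$ strongly separates $\mathbb P$ from $\mathbb Q$. That is, $|\mathbb Ef-\mathbb E_{\mathbb Q}f|=O(\sqrt{\mathrm{Var}_{\mathbb P}f}+\sqrt{\mathrm{Var}_{\mathbb Q}f})$.*

*Proof.* For (i), average Theorem 3 over $(u,u')$ and use Cauchy–Schwarz. For (ii), center $f$ under $\mathbb Q$, average over $u'$, and use $|\mathbb E[f\mathbf 1_{\mathcal G}]-\mathbb P(\mathcal G)\mathbb Ef|\le\sqrt{\mathrm{Var}_{\mathbb P}f}$. ∎

The resulting phase diagram is as follows.

| Regime | Partial recovery |
|---|---|
| fixed $s\le 1/(d-1)$ | impossible |
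| fixed $s\in(1/(d-1),1)$ | time $\exp(n^{\delta^\star+o(1)})$ suffices; degree $n^{\delta}$ fails for all $\delta<\delta^\star$ |
| $s\to1$ and $1-s\ge(\log\log n)^3/\log n$ | feasible; every polylogarithmic degree fails |
| $1/\log n\le1-s=O(\log\log n/\log n)$ | quasi-polynomial time suffices |

In particular, the lower bound leaves no analogue of the easy phase above Otter's threshold.

**Remark 1.1.** Theorem 3 follows the conditional low-degree framework of [BEH+, DDL], in which polynomials are normalized under the null model. It is evidence of hardness. It is not a lower bound against all algorithms, and the low-degree heuristic is known to fail on some problems [BHJK]. The match with Theorem 2 refers to the usual correspondence between degree $D$ and time $\exp(\tilde O(D))$.

**Remark 1.2.** Theorems 1 and 2 remain true conditionally on both graphs being simple. Indeed, $G$ and $G'$ are i.i.d. given $K$, so this event has probability at least $\mathbb P(G\text{ is simple})^2$, which is bounded away from $0$. Theorem 3 is proved for multigraphs only.

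**General intuition on the exponent.** Suppose that the images of $k$ random vertices are known, and compare spheres of radius $\ell$ in the two graphs. The spheres of a true pair share about $\mu^\ell$ vertices, and those of an unrelated pair share about $(d-1)^{2\ell}/n$. We need the first number to dominate the second, and we need $k\mu^\ell\gg n$. The smallest such $k$ is about $n^{\delta^\star}$.

In the other direction, a subgraph of $K$ with $j=n^\delta$ edges has excess (edges minus vertices) at most about $j\log\mu/\log(n/j)$. Each unit of excess multiplies the number of possible shapes by about $j$. Each shape contributes $s^{2j}$ to the squared signal-to-noise ratio. The total decays when $\delta\log\mu/(1-\delta)<2\log(1/s)$, which is again $\delta<\delta^\star$.

**Related work.** Without noise, random regular graphs are aligned in polynomial time by distance profiles [Bol]. Two independent regular graphs can share only $n+\Theta(n/\log n)$ edges under any relabeling [DM]. Hardness of robust isomorphism is known on specially constructed instances, under the random 3XOR hypothesis [OWWZ]. We know of no earlier threshold or complexity result for noisy regular alignment.

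The principle that a dense common subgraph must be correctly aligned is due to Ding and Du [DD]. It was developed by Du [Du] and Vassaux [Vas], whose estimators search over all permutations. Lemma 4.1 adapts this principle, and the counting of edge orbits behind it, to our model. Comparing large neighborhoods through seeds, and guessing the seeds, are ideas of Mossel and Xu [MX]. The first bound in Theorem 1 is the regular analogue of [GML21], where small trees are also exchanged.

For sparse Erdős–Rényi graphs below Otter's threshold, low-degree bounds at degree $n^{o(1)}$ are proved in [DDL]. Conditioning on one value of $\pi^\star$ to address recovery is an idea of Li [Li]. For regular graphs, the lack of an explicit orthogonal basis is a recognized obstacle [Xu], and hardness has been studied for the different problem of noisy lifts [KY, Yu]. Harmonic representations such as Lemma 5.1 are classical in spirit [FM, DFL+]. The main new tool here is the rank argument of Sections 5.3–5.5.

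**Organization of the paper.** Section 2 gathers preliminaries. Theorems 1, 2 and 3 are proved in Sections 3, 4 and 5. Three auxiliary proofs are deferred to Appendix A.

## 2. Preliminaries

### 2.1 Definitions and notations

We write $L=\log n$. Positive constants $c,C$ depend only on $d,s_\infty,\eta$ and may change from line to line, and $n$ is always large.

A uniform perfect matching of $m$ points contains $i$ given disjoint pairs with probability
$$w_i(m)=\prod_{a=1}^i\frac1{m-2a+1}\le\Big(\frac em\Big)^i.\tag{2}$$
The inequality follows from $(m-1)!!\ge(m/e)^{m/2}$. We set $w_i(m)=0$ if $2i>m$.

Let $F$ be the set of *free* half-edges, those not covered by $K$. The probability of an admissible triple $(M,K,M')$ is proportional to
$$\omega(K)=\frac{s^{|K|}(1-s)^{N/2-|K|}}{(N-2|K|-1)!!}.\tag{3}$$
This has two consequences.

- **(P1)** Given $K$, the matchings $M$ and $M'$ are independent and uniform among those containing $K$.
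- **(P2)** Given $F$, the matchings $K$, $M\setminus K$ and $M'\setminus K$ are independent and uniform on $\Omega\setminus F$, $F$ and $F$.

Under (A), w.h.p.
$$\min(|F|,N-|F|)\ge n/L.\tag{4}$$

The *union graph* $U$ is the multigraph whose edge set is the disjoint union of the three matchings in (P2).

Let $\Gamma$ be the group of permutations of $\Omega$ that permute the blocks $\{u\}\times[d]$. We may assume that $\pi^\star$ is induced by a uniform $\gamma^\star\in\Gamma$, so that $H$ is the multigraph of $\gamma^\star M'$.

### 2.2 The 2-core of the intersection graph

The 2-core of a multigraph is its largest subgraph of minimum degree at least $2$. We denote that of $K$ by $K^{(2)}$. A *branch vertex* is a vertex of degree at least $3$.

The graph $K$ converges locally in probability to bond percolation with parameter $s_\infty$ on the $d$-regular tree. There, each edge at the root leads to an infinite open path with probability $\theta$, independently. Let $\mathcal A_r$ be the set of vertices at which two distinct half-edges each start a non-backtracking walk of length $r$ in $K$. Then
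$$V(K^{(2)})\subset\mathcal A_r,\qquad |\mathcal A_r|/n\xrightarrow{\ \mathbb P\ }c_2(r),\qquad c_2(r)\downarrow c_2\ \text{ as } r\to\infty.\tag{5}$$

**Lemma 2.1.** *Under (A), $K^{(2)}$ has $(c_2+o_{\mathbb P}(1))n$ vertices. For each $\varepsilon>0$ there is $r$ such that, w.h.p., all but $\varepsilon n$ of them are within distance $r$ in $K^{(2)}$ of a branch vertex of $K^{(2)}$.*

The proof is in Appendix A.1.

**Lemma 2.2.** *Let $J$ be a multigraph with degrees in $[2,d]$. Let $Y\subset V(J)$, and let $e(Y)$ be the number of edges touching $Y$. At most $2d^{r+1}(e(Y)-|Y|)$ vertices of $Y$ are within distance $r$ of a branch vertex.*

*Proof.* Let $\partial Y$ be the set of edges with exactly one endpoint in $Y$. Then
$$2(e(Y)-|Y|)=\sum_{y\in Y}(\deg y-2)+|\partial Y|.$$
Each vertex to be counted is within distance $r$ of a branch vertex in $Y$, or of the endpoint in $Y$ of an edge of $\partial Y$. Balls of radius $r$ have at most $d^{r+1}$ vertices. ∎

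## 3. Converse bound: switching small trees

*Proof of Theorem 1.* Fix an integer $r$. A vertex $u$ has *type 1* if its component in $K$ is a tree with at most $r$ vertices. It has *type 2* if it does not have type 1, but acquires it when some bridge $e$ of $K$ incident to $u$ is deleted. By local convergence, as $n\to\infty$ and then $r\to\infty$, the fraction of vertices of type 1 tends to $1-c_1$. The fraction of type 1 or 2 tends to $1-c_2$.

Local convergence also gives $a_r>0$ such that the following event $\mathcal E$ holds w.h.p.: each tree with at most $r$ vertices and degrees at most $d$ is isomorphic to at least $a_rn$ components of $K$.

Reveal $(M,\gamma^\star M')$ to the estimator, and condition on this pair and on $\hat\pi$. Call $(K,\gamma)$ a *state* if $K\subset M$ and $\gamma K\subset\gamma^\star M'$. By (3), its posterior weight is proportional to $\omega(K)$. Fix $u\in\mathcal C$. Call a state *right* if $\gamma$ sends $u$ to $\hat\pi(u)$, and *wrong* otherwise.

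Consider a right state in $\mathcal E$ in which $u$ has type 2. Let $\tau$ be the component of $u$ in $K\setminus e$. For each component $\tau'$ of $K$ isomorphic to $\tau$, choose an involution $\iota\in\Gamma$ that exchanges $\tau$ and $\tau'$, preserves $K\setminus e$, and fixes all other blocks pointwise. Then $(K\setminus e,\gamma\iota)$ is a wrong state, and
$$\frac{\omega(K\setminus e)}{\omega(K)}=\frac{1-s}{s(N-2|K|+1)}\ge\frac cn.$$

Each such right state produces at least $a_rn$ wrong states. Conversely, a wrong state $(K',\gamma')$ is produced at most $C_r$ times. Indeed, $\tau$ is the component of $u$ in $K'$, and $\tau'$ is the component of the vertex that $\gamma'$ sends to $\hat\pi(u)$. This leaves boundedly many choices for $e$ and $\iota$. Double counting gives
$$\mathbb P(u\text{ has type 2},\ \hat\pi(u)=\pi^\star(u),\ \mathcal E)\le C_r'\,\mathbb P(u\in\mathcal C,\ \hat\pi(u)\ne\pi^\star(u)).$$

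For type 1 we exchange the component of $u$ with another copy and delete no edge. The weight ratio is then $1$, so the corresponding probability is at most $C'_r/n$.

Now sum over $u$. Any estimator correctly matches only $o_{\mathbb P}(n)$ vertices of type 1. If $\mathrm{err}=o_{\mathbb P}(1)$, the same holds for type 2. Letting $r\to\infty$ proves the theorem. ∎

## 4. Achievability: the `SphereAlign` algorithm

### 4.1 Algorithm description

The algorithm guesses the images of a random set of seeds and extends each guess by comparing spheres. It keeps only the part of the extension that it can certify.

Let $\ell$ be the largest integer with $((d-1)/s)^\ell\le n/L^6$, and set
$$q=L^3\mu^{-\ell},\qquad R=\lfloor\tfrac12\log_dL\rfloor.$$
By (1), $\mu^\ell\ge c(n/L^6)^{1-\delta^\star}$. Hence $q\to0$ and $L^3\le qn\le Cn^{\delta^\star}L^9$.

For a neighbor $w$ of $u$ in $G$, let $B(u,w)$ be the set of vertices $x$ with $\mathrm{dist}_G(u,x)=\ell$ such that every shortest path from $u$ to $x$ goes through $w$.

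> **Algorithm `SphereAlign`.**
>
> 1. Put each vertex in a set $S$ independently with probability $q$. If $|S|>2qn$, return the empty map.
> 2. For every map $\varphi:S\to[n]$:
>    - **(a)** *Accept* $(u,u')$ if $u$ has at least two neighbors $w$ in $G$ with
>    $$|\{x\in S\cap B(u,w):\mathrm{dist}_H(u',\varphi(x))=\ell\}|\ge L^2/2.$$
>    - **(b)** Set $\psi_\varphi(u)=u'$ if $u'$ is the only vertex accepted with $u$. Then discard all vertices that share their image with another vertex.
>    - **(c)** Form the simple graph on the domain of $\psi_\varphi$ whose edges are the edges of $G$ sent to edges of $H$. Let $J_\varphi$ be its 2-core. Let $\mathcal C_\varphi$ be the set of vertices within distance $R$ in $J_\varphi$ of a branch vertex of $J_\varphi$.
> 3. Return the restriction of $\psi_\varphi$ to $\mathcal C_\varphi$, for a map $\varphi$ maximizing $|\mathcal C_\varphi|$.

The running time is $n^{2qn+O(1)}=\exp(O(n^{\delta^\star}L^{10}))$. In the analysis we take $\pi^\star=\mathrm{id}$, so that $H=G'$.

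### 4.2 Certified vertices are correct

In this subsection we ignore the loops and multiplicities of $U$.

**Lemma 4.1.** *W.h.p. the following holds for every injection $\sigma$ from a subset of $[n]$ to $[n]$. Let $W$ be the set of vertices moved by $\sigma$. Let $E$ be a set of edges of $U$ inside the domain of $\sigma$, each touching $W$, with $\sigma(E)\subset U$. Then*
$$|E|\le|W|+Cn\log L/L.$$

*Proof.* Condition on $F$ satisfying (4). By (P2) and (2), any $t$ given pairs of vertices are all edges of $U$ with probability at most $(CL/n)^t$.

*Step 1: a first moment bound.* The arcs $e\to\sigma(e)$, for $e\in E$, split $E\cup\sigma(E)$ into directed paths and cycles, which we call orbits. A cyclic orbit of length $a$ is *antipodal* if $\sigma^a$ exchanges the two endpoints of its edges. For a given $\sigma$, at most $n$ pairs can lie in antipodal orbits.

Let $z(E)$ be the number of cyclic orbits that are not antipodal, and let $z(\sigma)$ be the number of cycles of $\sigma$ in $W$. We claim that w.h.p., for all $(\sigma,E)$ as in the statement,
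$$|E|-z(E)\le|W|-z(\sigma)+x,\qquad x=C'n\log L/L.\tag{6}$$

There are at most $8^nn^{|W|-z(\sigma)}$ injections with given values of $|W|$ and $z(\sigma)$. To see this, choose the domain, the set $W$, one marked vertex in each cycle, and the images of the unmarked vertices of $W$. The images of the marked vertices are then forced.

Given $\sigma$, the set $E$ is determined by a starting pair and a length for each orbit. We may assume $|E\cup\sigma(E)|\le dn$. If there are $p$ non-antipodal orbits, paths included, the number of choices is at most $C^n\binom{n^2}{p}\le C^ne^nn^p$.

Finally, $|E\cup\sigma(E)|-p=|E|-z(E)$. The expected number of violations of (6) is therefore at most $(CL)^{dn}n^{-x}$. This tends to $0$ for large $C'$.

*Step 2: removing the cycle terms.* Let $\lambda(u)$ be the length of the cycle of $\sigma$ through $u$, with $\lambda(u)=\infty$ if there is none. For $e\in E$, let $\lambda(e)\ge2$ be the larger of the values at its endpoints. A non-antipodal cyclic orbit through $e$ has length at least $\lambda(e)$, so $z(E)\le\sum_{e}1/\lambda(e)$.

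For $m\in\{2,\dots,n,\infty\}$, apply (6) to the restriction of $\sigma$ to $\{\lambda\le m\}$ and to the edges of $E$ inside this set. We get
$$\sum_{2\le i\le m}\Big(1-\frac1i\Big)\Delta_i\le x,\qquad \Delta_i=|\{e\in E:\lambda(e)=i\}|-|\{u\in W:\lambda(u)=i\}|.$$
The weights $(1-1/i)^{-1}$ decrease from $2$ to $1$. Summation by parts gives $|E|-|W|=\sum_i\Delta_i\le2x$. ∎

Apply the lemma with $\sigma=\psi_\varphi$ restricted to $J_\varphi$, and with $E$ the set of edges of $J_\varphi$ touching $W$. By Lemma 2.2, w.h.p. and simultaneously for all $\varphi$,
$$|\{u\in\mathcal C_\varphi:\psi_\varphi(u)\ne u\}|\le Cd^{R}\,n\log L/L=o(n).\tag{7}$$

### 4.3 Intersections of spheres

Define $I(u,w,u')=\{x\in B(u,w):\mathrm{dist}_{G'}(u',x)=\ell\}$.

**Lemma 4.2 (True pairs).** *All but $o_{\mathbb P}(n)$ vertices $u$ of $K^{(2)}$ have two neighbors $w$ with $|I(u,w,u)|\ge\mu^\ell/L$.*

*Proof.* Fix $u$. The non-backtracking walks of length $\ell$ from $u$ in $G$ correspond to the vertices at depth $\ell$ of the $d$-regular tree. Call a walk *bad in $G$* if it is not the unique shortest path between its endpoints.

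A given walk intersects itself with probability $O(\ell^2/n)$. If it does not and is bad, then some path of length at most $\ell$ leaves it and comes back to it. Given the walk, the expected number of such paths is $O(\ell^2(d-1)^\ell/n)$. So each walk is bad with probability $O(L^{-4})$.

The walks that are not bad span a subtree of the regular tree, whose edges correspond to distinct edges of $G$. Declare such an edge open if it lies in $K$. Open the other tree edges independently with probability $s$. This is a Bernoulli percolation independent of $M$, so the expected number of open walks that are bad in $G$ is $O(\mu^\ell L^{-4})$. Since $(K,M')$ has the same law as $(K,M)$, the expected number of paths of $K$ of length $\ell$ from $u$ that are bad in $G'$ obeys the same bound. By Markov's inequality, w.h.p. these two numbers add up to less than $\mu^\ell/L$.

For the $d$ half-edges $h$ at $u$, the numbers $Z_\ell(h)$ of open walks starting with $h$ are independent. Moreover $\mathbb P(Z_\ell(h)\ge2\mu^\ell/L)\ge\theta-o(1)$. Indeed, for any fixed $m$, a surviving branching process has at least $m$ individuals at a large fixed depth $t$, with probability close to $1$. By Chebyshev's inequality it then has at least $m\mu^{\ell-t}/2$ individuals at depth $\ell$, with probability $1-O(1/m)$.

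Let $\mathcal A$ be the set of vertices at which two half-edges each start at least $\mu^\ell/L$ paths of $K$ of length $\ell$ that are bad in neither graph. We have shown that $\mathbb E|\mathcal A|\ge(c_2-o(1))n$, and every vertex of $\mathcal A$ has the stated property. Both $\mathcal A$ and $V(K^{(2)})$ lie in $\mathcal A_r$ for each fixed $r$. Hence (5) gives $\mathbb E|V(K^{(2)})\setminus\mathcal A|=o(n)$. ∎

Let $r_0=\lceil(\log L)^2\rceil$, and call $u$ *tree-like* if its ball of radius $3r_0$ in $U$ is a tree. This ball has $n^{o(1)}$ vertices. By (P2) and (4), all but $o_{\mathbb P}(n)$ vertices are tree-like.

**Lemma 4.3 (False pairs).** *W.h.p., for every tree-like $u$ and every $u'\ne u$, at most one neighbor $w$ of $u$ has $|I(u,w,u')|>\mu^\ell/(10L)$.*

*Proof.* *Step 1: spheres of $K$.* W.h.p., for all vertices $y$ and all $t\le\ell$,
$$|\{x:\mathrm{dist}_K(y,x)=t\}|\le CL\mu^t.\tag{8}$$
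Indeed, the left side is dominated by the size $Z_t$ of generation $t$ in the percolated regular tree. The offspring $\xi\sim\mathrm{Bin}(d-1,s)$ satisfies $\mathbb Ee^{z\xi}\le e^{\mu z(1+z)}$ for $z\in[0,1]$. Iterating from $z=c\mu^{-t}$, with $c$ small, gives $\mathbb E\exp(cZ_t/\mu^t)\le C$. A union bound proves (8).

*Step 2: merging vertices.* Let $T_1$ and $T_2$ be breadth-first trees of depth $\ell$, rooted at $u$ in $G$ and at $u'$ in $G'$. View them as subgraphs of $U$, so that their common edges lie in $K$. Let $T_1^i,T_2^i$ be their truncations at depth $i$. Call a vertex *merging* if it has the same depth in both trees but different parent edges.

Each component of $T_1^i\cap T_2^i$ contains at most one merging vertex. To see this, let $y_1$ and $y_2$ be its vertices closest to the roots of $T_1$ and $T_2$. Off the path from $y_1$ to $y_2$, the two parent edges coincide. Along this path, the difference of the two depths is strictly monotone.

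Write $e(\cdot)$ and $v(\cdot)$ for the numbers of edges and vertices. The number of components of $T_1^i\cap T_2^i$ equals
$$e(T_1^i\cup T_2^i)-v(T_1^i\cup T_2^i)+2.\tag{9}$$
Condition on $F$ satisfying (4), and explore the two balls of radius $i$ one pair at a time. The quantity (9) is at most the number of steps that reach an already seen vertex, where $u$ and $u'$ count as seen from the start. There are at most $C(d-1)^i=O(n/L^6)$ steps. By (P2), each reaches a seen vertex with conditional probability at most $CL(d-1)^i/n$. By the Chernoff bound, w.h.p. for all $u\ne u'$ and $i\le\ell$, the number of merging vertices at depth $i$ is at most
$$CL\big(1+(d-1)^{2i}/n\big).\tag{10}$$

*Step 3: conclusion.* A vertex $x\in I(u,w,u')$ has depth $\ell$ in both trees. Climb from $x$ as long as the two parent edges coincide. Since $u\ne u'$, we stop at a merging vertex $y$ of depth $i\ge1$, and $\mathrm{dist}_K(y,x)=\ell-i$. By (8) and (10), the number of $x$ with $i>r_0$ is at most
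$$CL^2\sum_{r_0<i\le\ell}\mu^{\ell-i}\Big(1+\frac{(d-1)^{2i}}n\Big)\le CL^2\mu^\ell\Big(\mu^{-r_0}+\frac{((d-1)/s)^\ell}{n}\Big)=o(\mu^\ell/L).$$

Suppose there were two merging vertices at depth at most $r_0$. By (9), the connected graph $T_1^{r_0}\cup T_2^{r_0}$ would contain a cycle, which is impossible for tree-like $u$. So there is at most one, and its descendants in $T_1$ meet at most one set $B(u,w)$. ∎

### 4.4 Proof of Theorem 2

W.h.p. $|S|\le2qn$. By (7), it suffices to show that $|\mathcal C_\varphi|\ge(c_2-o_{\mathbb P}(1))n$ for the correct guess $\varphi=\mathrm{id}$.

The seeds are independent of the graphs, and $q\mu^\ell/L=L^2$. By the Chernoff bound, w.h.p. every set $I(u,w,u')$ of size at least $\mu^\ell/L$ contains at least $L^2/2$ seeds. Likewise, every such set of size at most $\mu^\ell/(10L)$ contains fewer.

By Lemma 4.3, a tree-like vertex can then be accepted only with itself. Each vertex that is not tree-like causes at most one tree-like vertex to be discarded in step 2(b). Let $X$ be the set of vertices of $K^{(2)}$ that are not both tree-like and correctly matched by $\psi_\varphi$. By Lemma 4.2, $|X|=o_{\mathbb P}(n)$.

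Delete $X$ from $K^{(2)}$, and then repeatedly delete vertices of degree at most $1$. What remains is a subgraph of $J_\varphi$. The set $Y$ of all deleted vertices satisfies $e(Y)\le|Y|+d|X|$ in $K^{(2)}$, so Lemmas 2.1 and 2.2 give $|Y|=o_{\mathbb P}(n)$.

Fix $r$. Since $R\to\infty$, the set $\mathcal C_\varphi$ contains every vertex of $K^{(2)}$ that is within distance $r$ of a branch vertex and at distance more than $r+1$ from $Y$. Lemma 2.1 concludes the proof. ∎

## 5. The hard phase: lower bound for low-degree polynomials

We work under the assumptions of Theorem 3 and set
$$\delta=(1-\eta)\delta^\star,\qquad D=n^\delta,\qquad\kappa=\frac{(1+\eta)\log\mu}{1-\delta},\qquad\varepsilon_n=\frac{(\log L)^2}{L}.$$
Both $1-\delta$ and $\kappa$ lie between positive constants, and $\varepsilon_n=o(1-s)$. By (1),
$$\kappa\delta\le2(1-\eta^2)\log(1/s).\tag{11}$$
Throughout this section, $j\le D$.

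### 5.1 Harmonic decomposition

A *$j$-matching* $\alpha$ is a set of $j$ disjoint pairs of half-edges. We write $\operatorname{supp}\alpha$ for the set of half-edges it covers, and $x_\alpha(M)=\mathbf 1_{\alpha\subset M}$. In the $L^2$ space of the uniform perfect matching, let $V_j=\mathrm{span}\{x_\alpha:|\alpha|\le j\}$. Let $W_j$ be the orthogonal complement of $V_{j-1}$ in $V_j$, with $W_0=V_0$.

A family $a=(a_\alpha)$ indexed by $j$-matchings defines a function on $\Omega^{2j}$. Its value at $(h_1,\dots,h_{2j})$ is the coefficient of $\{h_1h_2,\dots,h_{2j-1}h_{2j}\}$, or $0$ if two entries coincide. We call $a$ *harmonic* if the sum of this function over any one coordinate vanishes. Set $f_a=\sum_\alpha a_\alpha x_\alpha$.

**Lemma 5.1.** *The map $a\mapsto f_a$ is a bijection from harmonic families onto $W_j$, and $\sum_\alpha a_\alpha^2\le N^j\|f_a\|^2$.*

*Proof.* Let $a$ be harmonic and $|\beta|\le j$. Splitting according to $\beta_1=\alpha\cap\beta$ gives
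$$\mathbb E[f_a\mid\beta\subset M]=\sum_{\beta_1\subset\beta}w_i(N-2|\beta|)\sum_{\beta_2}a_{\beta_1\cup\beta_2},\qquad i=j-|\beta_1|,$$
where $\beta_2$ ranges over the $i$-matchings of $\Omega\setminus\operatorname{supp}\beta$. Apply harmonicity to each of the $2i$ coordinates of $\beta_2$. The signs cancel, so the inner sum is unchanged if $\beta_2$ ranges instead over the $i$-matchings of $\operatorname{supp}(\beta\setminus\beta_1)$.

If $|\beta|<j$ there are no such matchings, which shows that $f_a\in W_j$. For $|\beta|=j$, multiply by $a_\beta w_j(N)$ and sum over $\beta$:
$$\|f_a\|^2=w_j(N)\sum_{i=0}^jw_i(N-2j)\sum_{|\beta_1|=j-i}\ \sum_{|Z|=2i}\Big(\sum_{\operatorname{supp}\beta_2=Z}a_{\beta_1\cup\beta_2}\Big)^2.$$
Here $Z$ is disjoint from $\operatorname{supp}\beta_1$. All terms are nonnegative, so the term $i=0$ gives the inequality, and hence injectivity.

Conversely, let $f\in W_j$. The family $(\mathbb E[fx_\alpha])_{|\alpha|=j}$ determines $f$. It is harmonic, because $\sum_{h'}x_{\beta\cup\{hh'\}}=x_\beta$ for $h\notin\operatorname{supp}\beta$. Comparing dimensions gives surjectivity. ∎

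Define the operators
$$Af(K)=\mathbb E[f(M)\mid K],\qquad T=A^*A.$$
By (P1), $Tf(M)=\mathbb E[f(M')\mid M]$.

**Lemma 5.2.** *The operator $T$ preserves $W_j$, and its norm on $W_j$ is at most $\rho_j:=s^je^{\varepsilon_nj}$.*

The proof is in Appendix A.2.

### 5.2 The conditioning event

View a partial matching $\alpha$ as a multigraph without isolated vertices. Its *excess* $\mathrm{ex}(\alpha)$ is the maximum of edges minus vertices over its subgraphs, the empty one included. Equivalently, it is the least number of edges to delete so that every component has at most one cycle.

Let $\mathcal G$ be the $\Gamma$-invariant event on which:

- **(G1)** $|F|\ge n/L$;
- **(G2)** for every $t\ge1$, the graph $K$ has at most $L(6d)^t$ cycles of length $t$;
- **(G3)** every $\alpha\subset K$ with $|\alpha|\le D$ has $\mathrm{ex}(\alpha)\le\kappa|\alpha|/L$.

**Lemma 5.3.** $\mathbb P(\mathcal G)\to1$.

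The proof is in Appendix A.3.

### 5.3 Reduction to a rank bound, proof of Theorem 3

Fix a vertex $o$, called the root, and let $\Gamma_o\subset\Gamma$ be its stabilizer. Let $W_j^o$ be the space of $\Gamma_o$-invariant elements of $W_j$. Let $X_j$ be the operator $f\mapsto\mathbf 1_{\mathcal G}Af$ from $W_j^o$ to the $L^2$ space of $K$. The space $W_j^o$ is very large, but $X_j$ is close to an operator of small rank.

**Proposition 5.4.** *For $1\le j\le D$ we can write $X_j=Y_j+E_j$, where $E_j$ has Hilbert–Schmidt norm at most $1$ and*
$$\operatorname{rank}Y_j\le r_j:=\exp\big(\kappa\delta j+C\sqrt j+C\varepsilon_nj\big).$$

*Proof of Theorem 3.* After relabeling $H$ we may assume $u=u'=o$, so that $\gamma^\star$ is uniform on $\Gamma_o$. As a function of $(M,\gamma^\star M')$, the polynomial $f$ lies in $V_D\otimes V_D$. The law of this pair restricted to $\mathcal G$ is invariant under $\Gamma_o\times\Gamma_o$. We may therefore average $f$ over this group, which does not increase its norm under $\mathbb Q$.

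Now $f=\sum f_{ik}\,e_i\otimes e_k$ for an orthonormal basis $(e_i)$ of $\bigoplus_{j\le D}W_j^o$. By (P1) and Cauchy–Schwarz,
$$\big|\mathbb E[f\mathbf 1_{\mathcal G}\mid\pi^\star(o)=o]\big|=\Big|\sum_{i,k}f_{ik}\mathsf B_{ik}\Big|\le\sqrt{\mathbb E_{\mathbb Q}f^2}\,\sqrt{\operatorname{tr}\mathsf B^2},$$
where $\mathsf B_{ik}=\mathbb E[\mathbf 1_{\mathcal G}\,Ae_i\,Ae_k]$.

On this space $0\preceq\mathsf B\preceq T$. The operator $T$ commutes with $\Gamma$, so it preserves each $W_j^o$. Lemma 5.2 then gives
$$\operatorname{tr}\mathsf B^2\le\operatorname{tr}(\mathsf BT)\le1+\sum_{1\le j\le D}\rho_j\|X_j\|_{\mathrm{HS}}^2.$$

Let $P$ be the orthogonal projection onto the range of $Y_j$. Since $\|X_j\|_{\mathrm{op}}^2\le\rho_j$,
$$\|X_j\|_{\mathrm{HS}}^2=\|PX_j\|_{\mathrm{HS}}^2+\|(I-P)E_j\|_{\mathrm{HS}}^2\le r_j\rho_j+1.$$
Using (11), $\varepsilon_n=o(1-s)$ and $\log(1/s)\ge1-s$, we conclude that
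$$\operatorname{tr}\mathsf B^2\le1+\sum_{j\ge1}(r_j\rho_j^2+\rho_j)\le1+2\sum_{j\ge1}e^{C\sqrt j-\eta^2(1-s)j}\le e^{C'/(1-s)}.\qquad∎$$

It remains to prove Proposition 5.4. Define the *branching* of a partial matching by
$$b(\alpha)=\sum_{v\in[n]}(\deg_\alpha v-2)_+,$$
which depends only on $\operatorname{supp}\alpha$. Let
$$b_0=C_1\Big(1+\frac{j\log L}{L}\Big),$$
where the constant $C_1$ is chosen in Section 5.5. Call a $j$-matching *light* if $b(\alpha)\le b_0$, and *heavy* otherwise.

By Lemma 5.1, each $f\in W_j^o$ equals $f_a$ for a unique harmonic $a$. By uniqueness, $a$ is $\Gamma_o$-invariant. We set
$$Y_jf=\mathbf 1_{\mathcal G}\sum_{\alpha\text{ light}}a_\alpha Ax_\alpha,\qquad E_jf=\mathbf 1_{\mathcal G}\sum_{\alpha\text{ heavy}}a_\alpha Ax_\alpha.$$
By (P1),
$$Ax_\alpha(K)=\sum_{\beta\subset\alpha}\mathbf 1_{\beta\subset K}\,\mathbf 1_{\operatorname{supp}(\alpha\setminus\beta)\subset F}\;w_{j-|\beta|}(|F|).\tag{12}$$

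### 5.4 The light part has small rank

By (12), $Y_jf$ is a linear combination of the functions
$$\mathbf 1_{\mathcal G}\,\mathbf 1_{\beta\subset K}\,\mathbf 1_{Z\subset F}\,w_{|Z|/2}(|F|).$$
Here $Z$ is disjoint from $\operatorname{supp}\beta$, and their union has size $2j$ and branching at most $b_0$. The coefficient of such a function depends only on the $\Gamma_o$-orbit of $(\beta,Z)$. By (G3), the function vanishes unless $\mathrm{ex}(\beta)\le k:=\kappa j/L$. So the rank of $Y_j$ is at most the number of orbits satisfying these constraints.

Draw each half-edge of $Z$ as an edge to a new leaf of a special color. An orbit is then determined by an unlabeled multigraph with colored leaves, together with the position of the root if it is present. This multigraph has at most $2j$ edges, branching at most $b_0$ and excess at most $k$. The root accounts for a factor of at most $2j+1$. We count the multigraphs in three steps.

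*Components without branch vertices.* These are cycles, and paths with zero, one or two special ends. They are described by four partitions of integers not exceeding $2j$, which gives at most $e^{C\sqrt j}$ choices.

*The skeleton.* In the other components, suppress the vertices of degree $2$. Every edge of the resulting *skeleton* touches a branch vertex. So the skeleton has $m\le\min(3b_0,2j)$ edges and at most $2m$ vertices, and its excess $k'$ is at most $k$.

Deleting $k'$ edges leaves a graph with at most one cycle in each component. Up to isomorphism there are at most $C^m$ such graphs, colors included. The number of ways to restore the deleted edges is at most
$$\binom{4m^2+k'}{k'}\le m^{k'}\Big(\frac{5em}{k'}\Big)^{k'}\le m^{k'}e^{5m}.$$
Summing over $m$ and $k'$, there are at most $C^{b_0}(2j)^k$ skeletons.

*The lengths of skeleton edges.* There are at most $\binom{2j}{m}$ choices. With $t=1/\min(j,L)$,
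$$\binom{2j}{m}\le t^{-m}(1+t)^{2j}\le\min(j,L)^{3b_0}e^{2+2j/L}\le Cj^{3C_1}e^{C\varepsilon_nj}.$$

Since $j\le n^\delta$, we have $(2j)^k\le\exp(\kappa\delta j+Cj/L)$. Multiplying these bounds gives $\operatorname{rank}Y_j\le r_j$.

### 5.5 The heavy part is small

A heavy matching may have small excess if it has many leaves. Regularity rules out a large contribution from such matchings, through the next lemma. Let $\mathrm{lf}(\alpha)$ be the number of vertices other than $o$ with degree $1$ in $\alpha$.

**Lemma 5.5.** *If $a$ is harmonic and $\Gamma_o$-invariant, then for every $m$,*
$$\sum_{\mathrm{lf}(\alpha)=m}a_\alpha^2\le C^j\Big(\frac jn\Big)^{m/2}\sum_\alpha a_\alpha^2.$$

*Proof.* View $a$ as a function on $\Omega^{2j}$. Fix a set $\Lambda$ of $m$ coordinates, and fix the values of the other coordinates. Call the root and the vertices of the fixed coordinates *forbidden*.

For $y\in\Omega^\Lambda$, let $g(y)=1$ if the $y_i$ lie at distinct vertices that are not forbidden, and $g(y)=0$ otherwise. Let $y,y'$ be independent and uniform on $\Omega^\Lambda$. Then $\mathbb Eg\ge2^{-m}$. By invariance, $a$ is constant on $\{g=1\}$. Put
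$$\Delta(y,y')=\sum_{I\subset\Lambda}(-1)^{|I|}g(y'_I,y_{\Lambda\setminus I}).$$
By harmonicity, the terms with $I\ne\emptyset$ are orthogonal to $a(y)$. Hence
$$\mathbb E[a^2g]=\frac{(\mathbb E[ag])^2}{\mathbb Eg}=\frac{(\mathbb E[a\Delta])^2}{\mathbb Eg}\le8^m\,\mathbb P(\Delta\ne0)\,\mathbb E[a^2].$$

Say that one of the $2m$ variables $y_i,y'_i$ *collides* if its vertex is forbidden or is shared with another variable. If neither $y_i$ nor $y_i'$ collides for some $i$, the terms of $\Delta$ cancel in pairs. So $\Delta\ne0$ requires at least $m$ colliding variables. When the variables are revealed one by one, at least $m/2$ of them must then fall on a forbidden or previously seen vertex. Therefore
$$\mathbb P(\Delta\ne0)\le4^m\Big(\frac{4j+1}{n}\Big)^{m/2}.$$
Summing over the fixed coordinates and over the at most $4^j$ sets $\Lambda$ proves the lemma. ∎

Let $p_\alpha(K)$ be the average of $Ax_{\gamma\alpha}(K)$ over $\gamma\in\Gamma_o$.

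**Lemma 5.6.** *On $\mathcal G$, every $j$-matching satisfies $p_\alpha(K)\le n(CL/n)^j$.*

*Proof.* Since $\Gamma_o$ has index $n$, we may take $\gamma$ uniform on $\Gamma$ at the cost of a factor $n$. Let $\beta\subset\alpha$. By (G3), the event $\gamma\beta\subset K$ is impossible unless $\mathrm{ex}(\beta)\le\kappa j/L$.

In that case, delete $\mathrm{ex}(\beta)$ edges so that each component stays connected and has at most one cycle. The vertices of a tree component with $t$ edges can be placed in $K$ in at most $nd^t$ ways. By (G2), those of a unicyclic component with $t$ edges can be placed in at most $(CL)^t$ ways. Each placement of all $v$ vertices has probability at most $(2/n)^v$. Thus
$$\mathbb P_\gamma(\gamma\beta\subset K)\le(CL/n)^{|\beta|-\mathrm{ex}(\beta)}\le e^{\kappa j}(CL/n)^{|\beta|}.$$
By (2) and (G1), $w_i(|F|)\le(eL/n)^i$. Summing over the $2^j$ terms of (12) gives the claim. ∎

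*End of the proof of Proposition 5.4.* Let $\mathcal M$ be the class of $j$-matchings with $v$ vertices, $\mathrm{lf}=m$ and branching $b$. Counting degrees gives $2(v-j)\le m+1-b$. Hence
$$\mathbb E\sum_{\alpha\in\mathcal M}p_\alpha=|\mathcal M|\,w_j(N)\le\binom nv2^{dv}(2j)^j\Big(\frac eN\Big)^j\le C^j\Big(\frac nj\Big)^{(m+1-b)/2}.\tag{13}$$

Both $a$ and $\mathcal M$ are $\Gamma_o$-invariant. By Cauchy–Schwarz,
$$\Big(\sum_{\alpha\in\mathcal M}a_\alpha Ax_\alpha\Big)^2=\Big(\sum_{\alpha\in\mathcal M}a_\alpha p_\alpha\Big)^2\le\Big(\sum_{\alpha\in\mathcal M}a_\alpha^2\Big)\Big(\max_\alpha p_\alpha\Big)\sum_{\alpha\in\mathcal M}p_\alpha.$$

Let $E_{\mathcal M}$ be the operator $f_a\mapsto\mathbf 1_{\mathcal G}\sum_{\alpha\in\mathcal M}a_\alpha Ax_\alpha$. Its squared Hilbert–Schmidt norm equals $\mathbb E\sup_{\|f\|=1}(E_{\mathcal M}f(K))^2$. By Lemmas 5.1, 5.5, 5.6 and (13),
$$\|E_{\mathcal M}\|_{\mathrm{HS}}^2\le C^jN^j\Big(\frac jn\Big)^{m/2}\cdot n\Big(\frac{CL}n\Big)^j\cdot\Big(\frac nj\Big)^{(m+1-b)/2}\le n^2(CL)^jn^{-(1-\delta)b/2}.$$
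The number of leaves has cancelled. There are at most $n^3$ heavy classes, so
$$\|E_j\|_{\mathrm{HS}}\le n^4e^{j\log L}\exp\Big(-\frac{(1-\delta)C_1}{4}(L+j\log L)\Big).$$
This is at most $1$ once $C_1\ge16/(1-\delta)$. Together with Section 5.4, this proves the proposition. ∎

## 6. Conclusion and research directions

Regularity leaves the information-theoretic threshold at the percolation threshold of the intersection graph, but it changes the computational picture. The seeded algorithm and the rank argument lead to the same exponent $\delta^\star$, which is positive at every constant noise level. Several questions remain open.

**Optimal overlap with errors.** If a positive fraction of errors is allowed, the optimal overlap lies between $c_2$ and $c_1$. We have not determined it.

**Polynomial time.** Our results place the noise tolerated in quasi-polynomial time at $(\log n)^{-1+o(1)}$, subject to the low-degree heuristic. We expect polynomial time to be achievable when $1-s=O(1/\log n)$.

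**Stronger evidence of hardness.** It would be valuable to have a sum-of-squares lower bound, an average-case reduction, or a version of Theorem 3 normalized under $\mathbb P$.

**Other degree sequences.** Lemmas 5.1 and 5.2 do not use regularity. The rank argument may therefore extend to general configuration models.

## Appendix A. Additional proofs

### A.1 Proof of Lemma 2.1

We use [JL, Theorem 2.3] with $k=2$. Consider a configuration model with bounded degrees whose degree distribution converges to that of a variable $\xi$ with positive mean. Let $\xi_p$ be its thinning with retention probability $p$, and let $h(p)=\mathbb E[\xi_p\mathbf 1_{\xi_p\ge2}]$. Let $\hat p$ be the largest $p\le1$ with $h(p)=p^2\mathbb E\xi$. Suppose that $\hat p>0$ and that $h(p)>p^2\mathbb E\xi$ just below $\hat p$. Then the fraction of vertices in the 2-core tends in probability to $\mathbb P(\xi_{\hat p}\ge2)$.

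By (P2), this applies to $K$ with $\xi\sim\mathrm{Bin}(d,s_\infty)$. The equation becomes $p=1-(1-s_\infty p)^{d-1}$, so $s_\infty\hat p=\theta$. The strict inequality follows from concavity. This proves the first claim.

With (5), it follows that $|\mathcal A_r\setminus V(K^{(2)})|/n\to0$ in probability as $n\to\infty$ and then $r\to\infty$. Membership in $\mathcal A_r$ is a local property. So $K$, marked by its 2-core, converges locally to the percolated tree marked by the union of its bi-infinite open paths. A surviving supercritical branching process almost surely has more than one infinite line of descent. Hence every marked vertex of the limit is at finite distance from a branch vertex of the marked subgraph. This proves the second claim. ∎

### A.2 Proof of Lemma 5.2

Let $|\alpha|=j$. We split the event $\alpha\subset M'$ according to $\beta=\alpha\cap K$. Write $i=j-|\beta|$ and $Z=\operatorname{supp}(\alpha\setminus\beta)$. Let $t_Z(M)$ be the number of pairs of $M$ inside $Z$.

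The $2i-t_Z$ pairs of $M$ that meet $Z$ must all be deleted, and $Z$ must then be paired as in $\alpha$. Thus
$$Tx_\alpha=\sum_{\beta\subset\alpha}s^{j-i}x_\beta\,g_i(t_Z),\qquad g_i(t)=(1-s)^{2i-t}\,\mathbb E\,w_i\big(2(2i-t)+2\xi\big).$$
Here $\xi\sim\mathrm{Bin}(m,1-s)$, with $m=N/2-(j-i)-(2i-t)\ge N/4$. Since $t\le i$,
$$0\le g_i(t)\le\mathbb E\frac1{(\xi+1)\cdots(\xi+i)}\le\frac1{((1-s)m)^i}\le\Big(\frac{CL}n\Big)^i.$$

Newton's formula gives $g_i(t)=\sum_{p\le i}\nabla^pg_i(0)\binom tp$, where $\nabla$ is the forward difference. Moreover $\binom{t_Z}{p}$ is the sum of $x_{\beta'}$ over the $p$-matchings $\beta'$ of $Z$. Hence $T$ preserves $V_j$, and modulo $V_{j-1}$,
$$Tx_\alpha\equiv\sum_{\beta\subset\alpha}s^{j-i}\,\nabla^ig_i(0)\sum_{\operatorname{supp}\beta'=Z}x_{\beta\cup\beta'}.$$
This formula defines a matrix indexed by $j$-matchings. Its absolute row sums are at most
$$\sum_{i}\binom ji s^{j-i}\Big(\frac{2CL}{n}\Big)^i(2j)^i=\Big(s+\frac{4CjL}n\Big)^j\le\rho_j.$$
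The action of $T$ on $V_j/V_{j-1}$ is a quotient of the action of this matrix, so its eigenvalues have modulus at most $\rho_j$. Being self-adjoint, $T$ preserves $W_j\cong V_j/V_{j-1}$, and its norm there equals its spectral radius. ∎

### A.3 Proof of Lemma 5.3

Property (G1) follows from (4). By (2), the expected number of cycles of length $t$ in $M$ is at most $(nd^2)^t(e/N)^t=(ed)^t$. So (G2) fails with probability at most $\sum_{t\ge1}2^{-t}/L$.

Suppose that (G3) fails. Take a subgraph attaining the excess, and remove its leaves repeatedly. We obtain a subgraph of $K$ with minimum degree at least $2$, with $j\le D$ edges and $v=j-k$ vertices, where $k>\kappa j/L$.

To specify such a subgraph, choose its vertices, two half-edges at each of them, $2k$ further half-edges, and a pairing. The expected number of these subgraphs is therefore at most
$$\frac{n^v}{v!}\binom d2^v\binom{dv}{2k}\,2^jj!\;\frac{s^j}{(N-2j)^j}\le\mu^j\Big(\frac jn\Big)^k\Big(\frac{Cj}k\Big)^{2k}e^{Cj^2/n}.$$
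Since $j<kL/\kappa$ and $j\le n^\delta$, the logarithm of the right side is at most
$$kL\Big(\frac{\log\mu}{\kappa}-(1-\delta)+o(1)\Big)=-kL\Big(\frac{\eta(1-\delta)}{1+\eta}-o(1)\Big),$$
uniformly in $j$ and $k$. The sum over $k\ge1$ and $j<kL/\kappa$ tends to $0$. ∎
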